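# Sublinear local algorithms for spanners of optimal stretch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study local access to graph spanners: deciding whether a given edge belongs to one fixed sparse spanner after probing only a small part of the graph. On general $n$-node graphs, the classical trade-off of stretch $2k-1$ with $\tilde O(n^{1+1/k})$ edges was known to be attainable with $o(n)$ probes only for $k\le 3$. We adapt a technique from local centrality estimation, in which a sampling phase blacklists whatever would be too expensive to explore. For every $k$ above an absolute constant, we obtain an algorithm that attains the classical trade-off on every graph with $\tilde O(n^{1-1/k})$ probes. We prove that this is optimal up to polylogarithmic factors, even if only connectivity must be preserved. For every $k\ge2$ we also obtain stretch $O(k)$ with $\tilde O(n^{1+1/k})$ edges and $\tilde O(n^{1-1/(5k)})$ probes. The previous algorithms for general $k$ have stretch $O(k^2)$ and are sublinear only on graphs of small maximum degree.

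## 1 Introduction

Spanners are a standard way of compressing the distances of a network. An *$\alpha$-spanner* of a graph $G$ is a subgraph in which the endpoints of each edge of $G$ are at distance at most $\alpha$, and $\alpha$ is called its *stretch*. Every $n$-node graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges [1], which is best possible under Erdős' girth conjecture. On a very large graph one may be unable to read the input, and may need only a few edges of the output. A *local computation algorithm* (LCA) [14] answers such requests one at a time. It keeps no memory between them, yet all its answers agree with a single solution.

This paper asks whether the classical trade-off can be attained locally. The algorithm receives an edge of $G$, probe access to $G$, and a random string shared by all queries. It must say whether the edge belongs to a $(2k-1)$-spanner with $\tilde O(n^{1+1/k})$ edges. The goal is to use $o(n)$ probes, whatever the degrees of $G$.

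Parter, Rubinfeld, Vakilian and Yodpinyanee [12] solved the problem for $k=2,3$. Arviv, Chung, Levi and Pyne [2] reduced the cost of those two cases to $\tilde O(n^{1-1/k})$. For general $k$, both papers give stretch $O(k^2)$. The better of their bounds is about $n^{2/3-3/(2k)}\Delta^2$, where $\Delta$ is the maximum degree, and on dense graphs this exceeds the size of the input. The problem thus remained open for every $k\ge4$. To our knowledge, no LCA with $o(n)$ probes on general graphs was known to achieve any constant stretch with $n^{4/3-\Omega(1)}$ edges.

**Our Results.** We settle the problem for all but finitely many $k$.

**Theorem 1.** *There is an absolute constant $k_0$ such that, for every $k\ge k_0$, there is an LCA for $(2k-1)$-spanners with $\tilde O(n^{1+1/k})$ edges that uses $\tilde O(n^{1-1/k})$ probes on every graph.*

Our proof gives $k_0=2\cdot10^8$, which we have not tried to optimize. Two of its ingredients give results for all $k$. The first loses a constant factor in the stretch, and the second restricts the degrees.

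**Theorem 2.** *For every $k\ge2$ there is an LCA for $60k$-spanners with $\tilde O(n^{1+1/k})$ edges that uses $\tilde O(n^{1-1/(5k)})$ probes on every graph.*

**Theorem 3.** *For every $k\ge2$ and $C\ge1$ there is an LCA for $(2k-1)$-spanners with $\tilde O(n^{1+1/k})$ edges that uses $\tilde O(\Delta^2n^{C/(C+1)})$ probes on graphs of maximum degree at most $\Delta=n^{C/k}$.*

Our last result is a matching lower bound, which holds regardless of stretch.

**Theorem 4.** *Let $n$ be even, and let $S$ be a positive integer with $4S\le\binom{n/2}{2}$. Suppose that on every $n$-node graph, with probability at least $2/3$, an LCA keeps at most $S$ edges, preserves the connected components, and uses at most $q$ probes per query. Then $q=\Omega(n^2/S)$.*

The probe complexity of the problem is therefore $\tilde\Theta(n^{1-1/k})$ for all $k\ge k_0$. Theorem 4 also shows that the $5$-spanner algorithm of [2] is optimal up to polylogarithmic factors. Stretch exactly $2k-1$ on general graphs remains open for $4\le k<k_0$.

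**Organization of the paper.** Section 1.1 fixes the model and Section 2 reviews earlier work. Section 3 presents the ingredients of the upper bounds and derives Theorems 1–3 from them. Section 4 proves Theorem 4. Appendix A contains the full constructions and the proofs of all lemmas.

### 1.1 Preliminaries and notation

The input is a simple, undirected, unweighted graph $G=(V,E)$ with $V=\{1,\dots,n\}$. Edges are ordered lexicographically. A *probe* returns the degree $\deg(v)$ of a node, or its $i$-th neighbor, or whether two given nodes are adjacent. In [2, 12] the last kind of probe also returns the position of the edge in the adjacency list. Our algorithms do not need this, and our lower bound allows it.

An LCA *for $\alpha$-spanners with $S$ edges and $q$ probes* must satisfy two conditions. For every random string, the edges it keeps form an $\alpha$-spanner. With probability at least $1-1/n$, it keeps at most $S$ edges and every query uses at most $q$ probes.

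We write $s=n^{1/k}$ and assume $k\le\log_2n$, since larger $k$ follow from $k=\lfloor\log_2 n\rfloor$. The $\tilde O$ notation hides fixed powers of $\log n$. We let $\lambda=\lceil10\ln n\rceil$ and omit immaterial roundings. Sampling probabilities above $1$ are read as $1$. Each statement made *with high probability* (w.h.p.) fails with probability $O(n^{-3})$, and the algorithms rely on polylogarithmically many such statements.

**Definition 1.** A *rule* is a random set of *kept* edges, together with a procedure that decides membership in it. Its *size* and *cost* are w.h.p. bounds on the number of kept edges and on the probes per query. An edge is *served with stretch $\alpha$* if its endpoints are joined by a path of at most $\alpha$ kept edges.

Our spanners are unions of polylogarithmically many rules, each using fresh random bits. A rule may have a *preprocessing* phase that does not depend on the queried edge. Every query repeats this phase with the same random bits and pays for it. *Listing* a node in a graph means finding all of its edges in that graph.

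## 2 Related work

One line of work concerns local access to spanning subgraphs with $(1+\epsilon)n$ edges in bounded-degree graphs. Levi, Ron and Rubinfeld [10] introduced the problem and proved an $\Omega(\sqrt n)$ lower bound. Lenzen and Levi [9] obtained polylogarithmic stretch with $\tilde O(n^{2/3})$ probes. Better bounds are known for expanders [13] and for random graphs [4].

The closest works are [12] and [2]. Their $O(k^2)$-spanners extend the construction of [9], and their $3$- and $5$-spanners use clustering in the style of Baswana and Sen [3]. Our Lemma 10 is a simple version of their technique of keeping one edge per pair of buckets. The lower bound of [12] is $\Omega(\min(\sqrt n,n^2/m))$ for keeping $o(m)$ out of $m$ edges. Theorem 4 goes beyond $\sqrt n$. Bodwin and Fleischmann [5] study a related model with a one-time preprocessing phase, in which they build spanning subgraphs by sampling edges until few useful ones remain. Our Lemma 6 follows the same principle, which goes back to the sampling lemma of Karger, Klein and Tarjan [8].

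Our starting point is the centrality algorithm of Bressan, Peserico and Pretto [6]. It lets samples drawn from the whole graph meet an exploration around the target node, as does FAST-PPR [11]. To obtain a worst-case bound, it first uses the samples to *blacklist* heavy nodes. These are accounted for by the samples alone, and every node left to explore is proved to have small degree. We carry this scheme over to spanners, but do not use the weighted estimators of [6]. The structure we explore locally is the hierarchy of Thorup and Zwick [15].

## 3 Sketch of the proofs

Throughout this section $t=O(\log n)$ is an integer with $t\ge2$, and $z=n^{1/t}$. The plan is to serve most kinds of edges with stretch $O(t)$, size $\tilde O(n)$ and cost $\tilde O(n/z)$. Since that size does not depend on $t$, we can take $t$ to be a small fraction of $k$ and absorb the constant in the stretch. The exact value $2k-1$ then matters only among nodes of degree $z^{O(1)}$. The steps are as follows.

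*1. Cheap labels.* Each node of degree at least $g$ gets as its label a node within distance $2$. Up to powers of $z$ there are $n/g$ labels, and a label is found with $\tilde O(z)$ probes.

*2. Spanning by sampling.* When there are few labels, one global sample of edges serves almost all the others.

*3. Bounded degrees.* A Thorup–Zwick spanner can be evaluated by letting a short search from the queried edge meet short searches from the top of the hierarchy.

*4. Blacklisting.* At intermediate degrees there are slightly too many labels for step 2. Sampling finds nodes adjacent to many labels, and we blacklist those labels and hand them to step 2. What remains has degree $z^{O(1)}$.

*5. Contracting the remainder.* A similar split, applied to groups of nodes, reduces the remainder to steps 2 and 3.

*6. Very large degrees.* These are handled with adjacency probes. In Theorem 1, this is the step that determines the cost $n^{1-1/k}$.

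### 3.1 Cheap labels

A random set of about $n/g$ centers dominates the nodes of degree at least $g$. However, a node needs about $g$ neighbor probes to find its center, and the centers need about $n$ probes to find their nodes. We let the two sides meet. Each center marks about a $1/z$ fraction of $g$ of its neighbors, and each node tries about $z$ neighbors in search of a mark. Appendix A.2 proves:

**Lemma 5.** *Let $z\le g\le n$. There is a rule of size $O(n)$ and cost $\tilde O(n/z)$ that gives each node $v$ of degree at least $g$ a* label *$c(v)\in V$, joined to $v$ by at most two kept edges. W.h.p. there are $\tilde O(z^2n/g)$ distinct labels. After preprocessing, $c(v)$ is computed with $\tilde O(z)$ probes.*

### 3.2 Spanning by sampling

We will use the next step with several kinds of labels, so we state it abstractly.

**Definition 2.** A *list system* with parameters $(L,M,\rho,Q)$ gives each node $v$ a list of $L$ slots. A slot is either empty, or holds an edge $\{v,u\}$ and a *tag*, which is a node joined to $u$ by at most $\rho$ already kept edges. There are at most $M$ distinct tags, and reading a slot takes at most $Q$ probes.

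We run the greedy spanner algorithm on the tags, feeding it random slots. It accepts only $O(Mz)$ of them, so after a long run few slots would still be accepted. Appendix A.3 proves:

**Lemma 6.** *For every list system and every $\beta\ge1$, there is a rule of size $\tilde O(\beta n+Mz)$ and cost $\tilde O((Mz/\beta+1)LQ)$ that serves all listed edges with stretch $4(\rho+1)t$.*

### 3.3 Bounded degrees

The construction of [15] uses nested random sets $C_0\supseteq C_1\supseteq\cdots$. Finding the nearest node of a high level may require exploring most of the graph. The key observation is that an edge needs a high level only if its distance to $C_i$ has grown by at most one at every earlier level. For such an edge, a search that stops at an intermediate level already ends close to the higher ones. Appendix A.4 proves:

**Lemma 7.** *Let $2\le b\le\Delta$, and let $1\le h\le\tau=O(\log n)$ be integers. Let $K$ be a graph of maximum degree at most $\Delta$ on a known set of $\nu\le\min(n,b^\tau)$ nodes. There is an LCA that always defines a $(2\tau-1)$-spanner of $K$, and w.h.p. keeps $\tilde O(b\nu)$ edges and lists $\tilde O(\Delta b^{\tau-h}+\Delta^h)$ nodes per query.*

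To obtain Theorem 3, take $K=G$, $b=s$, $\tau=k$ and $h=\lceil k/(C+1)\rceil$. A listing costs $O(\Delta)$ probes, and both $\Delta^2n^{1-h/k}$ and $\Delta^{h+1}$ are at most $\Delta^2n^{C/(C+1)}$.

### 3.4 Blacklisting

In this subsection and the next, assume $t\ge10^6$ and $z\ge2$. Fix $d$ with $z^{224}\le d\le n^{4/5}$, and let
$$W=\{v: d\le\deg(v)<z^5d\},\qquad N=z^2n/d .$$
Note that $z^{200000}\le n^{1/5}\le N\le n/z^{222}$. We label $W$ by Lemma 5 with $g=d$, obtaining $\tilde O(N)$ labels. Two nodes with the same label are joined by at most four kept edges.

*Expanding* $v\in W$ means finding all its neighbors in $W$ and their labels. This takes $\tilde O(z^6d)$ probes, so
$$\tilde O(N/z^9)\text{ expansions cost }\tilde O(n/z)\text{ probes.}\tag{1}$$
We cannot afford even one expansion per label. However, a node adjacent to very many labels can be recognized from a small part of its adjacency list. A single expansion then merges all those labels into one tag. Appendix A.5 proves:

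**Lemma 8.** *There is a rule of size $\tilde O(n)$ and cost $\tilde O(n/z)$, together with a subgraph $G'$ of $G[W]$, such that:*

1. *$G'$ has maximum degree less than $z^{20}$, and after preprocessing a node is listed in $G'$ with at most $z^{20}$ expansions;*
2. *if all edges of $G'$ are served with stretch $\alpha\ge1$, then all edges of $G[W]$ are served with stretch $\max(24t,\alpha+8)$.*

### 3.5 Contracting the remainder

The graph $G'$ has small degree, but it may have $n$ nodes, while by (1) we can afford only $\tilde O(N/z^{29})$ listings. We group nodes with equal labels into $\tilde O(N)$ blocks and inspect each block through a sample of its nodes. Blocks that see many other blocks receive tags by the method of Section 3.1. The others form a graph of degree $z^{O(1)}$, on which Lemma 7 saves the required power of $z$. Appendix A.6 proves:

**Lemma 9.** *There is a rule of size $\tilde O(n)$ and cost $\tilde O(n/z)$ that serves all edges of $G'$ with stretch $52t$.*

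### 3.6 Very large degrees

Appendix A.7 proves:

**Lemma 10.** *There is a rule of size $\tilde O(ns)$ and cost $\tilde O(n/s+n^{9/10})$ that serves with stretch $5$ all edges whose endpoints both have degree at least $n^{4/5}$.*

### 3.7 Combining the rules

For an edge $\{u,v\}$ with $\deg(v)\le\deg(u)$, let $d$ be the power of two with $d\le\deg(v)<2d$. We apply the rules below for each of the $O(\log n)$ values of $d$ and keep their union.

*Proof of Theorem 1.* Let $k\ge2\cdot10^8$ and $t=\lfloor k/31\rfloor$. Then $t\ge10^6$, $60t\le2k-1$ and $2\le s\le z\le s^{32}$. Every edge falls in one of four cases.

*Case $d>n^{4/5}$.* Lemma 10 applies, with cost $\tilde O(n/s)$.

*Case $\deg(u)\ge z^5d$.* Apply Lemma 5 with $g=z^5d\le n$. Give each node of degree in $[d,2d)$ its adjacency list as a list, and give the other nodes empty lists. The slot of a neighbor $u$ has tag $c(u)$ if $\deg(u)\ge g$, and is empty otherwise. The parameters are $L=2d$, $M=\tilde O(n/(z^3d))$, $\rho=2$ and $Q=\tilde O(z)$. Lemma 6 with $\beta=1$ gives stretch $12t$, size $\tilde O(n)$ and cost $\tilde O(n/z+dz)=\tilde O(n/z)$.

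*Case $\deg(u)<z^5d$ and $z^{224}\le d\le n^{4/5}$.* Lemmas 8 and 9 give stretch $52t+8\le60t$, size $\tilde O(n)$ and cost $\tilde O(n/z)$.

*Case $\deg(u)<z^5d$ and $d<z^{224}$.* Both degrees are below $z^{229}\le\Delta:=s^{7328}$. Apply Lemma 7 to the subgraph on $V$ formed by the edges whose endpoints both have degree at most $\Delta$, with $b=s$, $\tau=k$ and $h=15000$. The stretch is $2k-1$ and the size is $\tilde O(ns)$. The cost is $\tilde O(\Delta^2n/s^h+\Delta^{h+1})$. This is $\tilde O(n/s)$, because $2\cdot7328<h$ and $7328(h+1)<k$. ∎

*Proof of Theorem 2.* Let $t=5k$, so that $s=z^5$ and $z\le n^{1/10}$. Keep the at most $2sn$ edges with $d<s$. For $d>n^{4/5}$ use Lemma 10, whose cost is $\tilde O(n/z)$. For every other $d$, build the list system of the second case above with $g=d$, so that $M=\tilde O(z^2n/d)$. Lemma 6 with $\beta=s$ gives stretch $12t=60k$, size $\tilde O(ns)$ and cost $\tilde O(z^4n/s+dz)=\tilde O(n/z)$. ∎

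### 3.8 Remarks

**Time and randomness.** Our bounds count probes. We make no claim that the running time or the length of the shared random string is sublinear.

**Small $k$.** We need $k$ to be large because a constant number of factors $z$ are lost in Sections 3.4 and 3.5 and then recovered through Lemma 7. More careful accounting should lower $k_0$, but reaching $k=4$ seems to need a different treatment of intermediate degrees.

## 4 Lower Bounds

We prove Theorem 4. As in [10, 12], we show that a dispensable edge is hard to tell from an edge of a very small cut. We hide the difference by switching pairs of edges, a standard device in query lower bounds (see e.g. [7]).

Let $\mathcal P$ be the set of unordered pairs from $\{1,\dots,n/2\}$. For $X\subseteq\mathcal P$, define a graph $G_X$ on the nodes $(x,i)$ with $1\le x\le n/2$ and $i\in\{0,1\}$. Each pair $\{x,y\}$ contributes two edges. For $i=0,1$ it joins $(x,i)$ to $(y,1-i)$ if $\{x,y\}\in X$, and to $(y,i)$ otherwise. Adjacency lists are sorted by first coordinate. Each probe is then answered by looking up whether at most one pair, determined by the probe, lies in $X$.

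We may assume that the algorithm never exceeds $q$ probes, by stopping it and keeping the edge. For $e\in\mathcal P$, query the two edges contributed by $e$, and let $D_e$ be the event that neither is kept.

Draw $X$ uniformly among the subsets of size $4S$, and draw $e$ uniformly from $X$. In $G_{\{e\}}$ the two edges of $e$ form a cut, so $D_e$ has probability at most $1/3$. In $G_X$ a successful run keeps an edge of at most $S$ pairs, so $D_e$ has probability at least $\frac23\cdot\frac34=\frac12$.

Now fix $e$ and the random string. On $G_{\{e\}}$ the two queries look up at most $2q$ pairs other than $e$. Each of these lies in $X$ with probability at most $4S/|\mathcal P|$. If none does, the queries run identically on $G_X$. Hence $8qS/|\mathcal P|\ge\frac12-\frac13$, that is,
$$q\ge\frac{1}{48S}\binom{n/2}{2}.\qquad∎$$

## A TECHNICAL DETAILS

### A.1 Probability bounds

Consider a sum of independent $[0,1]$-valued variables, with mean $\mu$. By Chernoff's bounds, it exceeds $2\mu+\lambda$ with probability at most $e^{-\lambda}$. If $\mu\ge8\lambda$, it is below $\mu/2$ with probability at most $e^{-\lambda}$. We use these facts without comment, together with the following lemma.

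**Lemma 11.** *Suppose that in step $j=1,\dots,T$ a process draws $x_j$ uniformly from a finite set $X$, independently of the past. Let $\varphi_1\ge\dots\ge\varphi_{T+1}$ be functions from $X$ to $[0,B]$, where $\varphi_j$ is determined before step $j$. Except with probability $e^{-\lambda}$,*
$$\sum_{j=1}^T\varphi_j(x_j)\le B\quad\text{implies}\quad\sum_{x\in X}\varphi_{T+1}(x)\le\frac{4\lambda B|X|}{T}.$$

*Proof.* Let $\mu_j$ be the mean of $\varphi_j$ over $X$. Since $e^{-a}\le1-a/2$ on $[0,1]$, the expectation of $e^{-\varphi_j(x_j)/B}$ given the past is at most $e^{-\mu_j/(2B)}$. Therefore $\exp\big(\sum_{j\le T}(\mu_j/2-\varphi_j(x_j))/B\big)$ has expectation at most $1$. By Markov's inequality, except with probability $e^{-\lambda}$,
$$T\mu_{T+1}\le\sum_{j\le T}\mu_j\le2\lambda B+2\sum_{j\le T}\varphi_j(x_j).\qquad∎$$

### A.2 Proof of Lemma 5

For a node $v$ of degree at least $g$, let $\Gamma(v)$ be the set of its first $g$ neighbors. Let $S(v)$ be a sequence of $2\lambda z$ independent uniform elements of $\Gamma(v)$, with positions fixed by the random string.

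*Preprocessing.* Initially there are no centers and no marked nodes. Call $v$ *unserved* if it has degree at least $g$, is not a center, and has no marked node in $S(v)$. Draw $T=n/z^2$ uniform nodes in sequence. When the drawn node $v$ is unserved, it becomes a *center* and marks each node of $\Gamma(v)$ independently with probability $16\lambda/z$. Only the selected positions are probed. For each marked node, we keep the edge to the first center that marked it.

*Labels.* If at the end $S(v)$ contains a marked node, let $w$ be the first one. We keep $\{v,w\}$ and let $c(v)$ be the first center that marked $w$. Otherwise $c(v)=v$. At most $2n$ edges are kept. After preprocessing, labels and membership are decided with $\tilde O(z)$ probes.

*Number of centers.* Call a node *covered* once it lies in $\Gamma(x)$ for some center $x$. A fresh coin is tossed for a node when it first becomes covered. Fix $v$ and consider these coins for the first $g/2$ nodes of $\Gamma(v)$ to be covered. Since $g\ge z$, w.h.p. the following holds for all $v$ at all times: if half of $\Gamma(v)$ is covered, then at least $g/(2z)$ nodes of $\Gamma(v)$ are marked.

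A node $v$ can become a center only the first time it is drawn, and until then the process is independent of $S(v)$. If $g/(2z)$ nodes of $\Gamma(v)$ are marked at that time, $S(v)$ misses them with probability at most $e^{-\lambda}$. So w.h.p. every center covers more than $g/2$ new nodes, and there are at most $2n/g$ centers. The preprocessing then costs $\tilde O(Tz+(n/g)(g/z))=\tilde O(n/z)$.

*Number of labels.* Apply Lemma 11 with $X=V$, $B=2n/g$, and $\varphi_j$ the indicator of being unserved before step $j$. W.h.p. $\tilde O(z^2n/g)$ nodes are unserved at the end. Every label is a center or one of these nodes. ∎

### A.3 Proof of Lemma 6

Each node orders its slots at random. Its first nonempty slot, if any, is its *anchor*. We keep the edges of all anchors.

*Preprocessing.* We build a graph $J$ on the tags, initially without edges. Call a nonempty slot of $v$ *open* if its tag is at distance more than $2t-1$ in $J$ from the tag of the anchor of $v$. Draw $T=\lceil MzL/\beta\rceil$ slots uniformly from all $nL$ slots, in sequence. When a drawn slot is open, keep its edge and join the two tags in $J$.

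We also keep the edge of every slot that is still open at the end. After preprocessing, a query is decided by reading the lists of its two endpoints.

*Stretch.* Each edge of $J$ corresponds to a walk of at most $2\rho+2$ kept edges between its tags. Suppose a slot of $v$ holding $\{v,u\}$ is not open at the end. Walk from $v$ along its anchor to the anchor's tag, then along $J$ to the tag of the slot, then to $u$. The length is at most
$$1+2\rho+(2t-1)(2\rho+2)<4(\rho+1)t.$$

*Size.* The graph $J$ has no cycle of length at most $2t$. Such a graph on $\nu$ nodes has at most $\nu^{1+1/t}+\nu$ edges [1]. Since $\nu\le\min(M,n)$, this is at most $2Mz$. Apply Lemma 11 with $B=2Mz$ and $\varphi_j$ the indicator of being open. W.h.p. $O(\lambda Mz\cdot nL/T)=\tilde O(\beta n)$ slots stay open.

*Cost.* W.h.p. every node with $f\ge1$ nonempty slots finds its anchor within $\lceil\lambda L/f\rceil$ reads. A step of the preprocessing looks for that anchor with probability $f/(nL)$. Given the orders, each step therefore makes $O(\lambda)$ reads in expectation and at most $L+1$ reads always, independently of the other steps. W.h.p. the total is $\tilde O(T+L)$ reads. ∎

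### A.4 Proof of Lemma 7

Let $C_0$ be the node set of $K$. For $0<i<\tau$, let $C_i$ contain each node of $C_{i-1}$ independently with probability $1/b$. Let $C_\tau=\emptyset$. These sets are known without probes. Let $r_i(x)$ be the distance from $x$ to $C_i$, possibly infinite. When it is finite, let $p_i(x)$ be the smallest node of $C_i$ at that distance.

An orientation $(v,u)$ of an edge *stops at $i$* if $r_i(u)+1<r_{i+1}(v)$. The *level* of an edge is the least $i$ at which one of its orientations stops. Put $a=\tau-h$. Call a node $x$ *$i$-visible* if $r_i(x)\le i$ and, in case $i>a$, also
$$r_i(x)\le r_a(x)+i-a+1.\tag{2}$$

Consider an edge $\{u,v\}$ with no orientation stopping below $i$, and let $R_j=\max(r_j(u),r_j(v))$. Then $R_0=0$ and $R_{j+1}\le R_j+1$ for $j<i$. Since $R_\tau=\infty$, every edge has a level, and it is at most $\tau-1$. Since also $R_a\le\min(r_a(u),r_a(v))+1$, we obtain:

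(∗) *If $\{u,v\}$ has level at least $i$, then $u$ and $v$ are $i$-visible. If moreover $(v,u)$ does not stop at $i$, then $v$ is $(i+1)$-visible.*

*The spanner.* We keep two kinds of edges.

1. For each $i$ and each $i$-visible $x\notin C_i$, we keep the first edge $\{x,x'\}$ with $r_i(x')=r_i(x)-1$ and $p_i(x')=p_i(x)$.
2. For each node $v$, each $i$ and each $p\in C_i$, we keep the first edge $\{v,u\}$ of level $i$ such that $(v,u)$ stops at $i$ and $p_i(u)=p$, if there is one.

In item 1, the next node on a shortest path to $p_i(x)$ is a candidate for $x'$. Every candidate is $i$-visible, because $r_a(x')\ge r_a(x)-1$. Hence every $i$-visible $x$ is joined to $p_i(x)$ by at most $i$ kept edges.

*Stretch.* Let $\{v,u\}$ have level $i$, with $(v,u)$ stopping at $i$. Item 2 keeps an edge $\{v,u'\}$ of level $i$ with $p_i(u')=p_i(u)$. By (∗), both $u$ and $u'$ are $i$-visible. The stretch is thus at most $2i+1\le2\tau-1$.

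*Size.* Item 1 keeps at most $\tau\nu$ edges. In item 2, $p$ is a node of $C_i$ that is closer to $v$ than $C_{i+1}$ is. For $i<\tau-1$, order $C_i$ by distance from $v$. W.h.p. no prefix of length $\lambda b$ avoids $C_{i+1}$, so there are at most $\lambda b$ such nodes $p$. For $i=\tau-1$, w.h.p. $|C_i|=\tilde O(b)$.

*Evaluating a node.* We show how to find, for a given $x$, all $i$ such that $x$ is $i$-visible, together with $r_i(x)$ and $p_i(x)$.

In preprocessing, for each $a<i<\tau$, list all nodes within distance $i-a$ of $C_i$. This determines $r_i(w)$ and $p_i(w)$ for every $w$ with $r_i(w)\le i-a+1$. W.h.p. $|C_i|=\tilde O(b^{\tau-i})$, so this takes $\tilde O(b^{\tau-i}\Delta^{i-a})=\tilde O(\Delta^h)$ listings.

Given $x$, run a breadth-first search until a layer meets $C_a$ or the component is exhausted. Only nodes closer than $r_a(x)$ are listed, and w.h.p. there are at most $\lambda b^a$ of them. This settles all $i\le a$. If $r_a(x)=\infty$, then $x$ is not $i$-visible for any $i\ge a$.

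Otherwise, for $i>a$, consider the nodes $w$ with $\mathrm{dist}(x,w)\le r_a(x)$ and $r_i(w)\le i-a+1$. All of them are known, and one exists exactly when (2) holds. In that case $(r_i(x),p_i(x))$ is the lexicographic minimum of the pairs
$$\big(\mathrm{dist}(x,w)+r_i(w),\ p_i(w)\big).$$
Indeed, each pair gives the length and endpoint of a walk from $x$ to $C_i$, so none is smaller. The minimum is attained by the node at distance $r_a(x)$ from $x$ on a shortest path to $p_i(x)$.

*Answering a query.* Evaluate the two endpoints and all their neighbors, with $\tilde O(\Delta b^a)$ listings. This decides item 1. By (∗), when testing whether an edge of level at least $i$ stops at $i$, we may treat $r_{i+1}$ as infinite at nodes that are not $(i+1)$-visible. Trying $i=0,1,\dots$ in turn therefore gives the level and the stopping orientations of every edge incident to the two endpoints. This decides item 2. ∎

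### A.5 Proof of Lemma 8

Let $y=z^{10}$. A label is *free* until it is blacklisted. For $v\in W$, let $f(v)$ be the current number of distinct free labels among the neighbors of $v$ in $W$. Set $f(v)=0$ outside $W$.

*Preprocessing.* Draw $N$ uniform nodes in sequence. When the drawn node $x$ is in $W$, inspect each position of its adjacency list independently with probability $8\lambda/y$, and compute the labels of the nodes of $W$ found. If at least $y$ distinct free labels appear, call $x$ *heavy* and expand it. For each free label among its neighbors, keep one edge from $x$ to a node with that label, and blacklist the label.

W.h.p. each inspection costs an $\tilde O(1/y)$ fraction of our bound for an expansion. A heavy node blacklists at least $y$ labels, so there are $\tilde O(N/y)$ full expansions. By (1) the cost is $\tilde O(n/z)$. The number of edges kept is $\tilde O(N)$.

W.h.p. every drawn node with $f(x)\ge y^2$ is declared heavy, and it then blacklists $f(x)$ labels. Apply Lemma 11 with $B$ the number of labels, and with $\varphi_j(v)$ equal to the current $f(v)$ if this is at least $y^2$, and to $0$ otherwise. At the end, w.h.p.,
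$$\sum_{v:\,f(v)\ge y^2}f(v)=\tilde O(n).\tag{3}$$

*Edges with a blacklisted label.* Give each $v\in W$ its adjacency list as a list. The slot of a neighbor $u$ is nonempty if $u\in W$ and $c(u)$ is blacklisted. Its tag is the heavy node that blacklisted $c(u)$, which is within $5$ kept edges of $u$. Thus $L=z^5d$, $M=\tilde O(N/y)$, $\rho=5$ and $Q=\tilde O(z)$. Lemma 6 with $\beta=1$ serves with stretch $24t$ every edge of $G[W]$ that has a blacklisted label at an endpoint. Its size is $\tilde O(n)$, and its cost is that of $\tilde O(N/z^9)$ expansions.

*The other edges.* Among the edges of $G[W]$ with two free labels, call an edge *redundant* if an earlier edge shares an endpoint with it and has the same pair of labels. Expanding both endpoints decides this. Each node $v$ has at most $f(v)$ non-redundant edges.

We keep the non-redundant edges that have an endpoint with $f\ge y^2$. By (3) there are $\tilde O(n)$ of them. The remaining non-redundant edges form $G'$, whose maximum degree is less than $y^2=z^{20}$. To list $v$ in $G'$, expand $v$. If $f(v)<y^2$, also expand the far end of its first edge to each free label.

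Finally, the first edge with a given pair of labels is never redundant, so it is kept or lies in $G'$. Any other edge with that pair is served through it, with at most $4+4$ additional kept edges. ∎

### A.6 Proof of Lemma 9

By (1) and Lemma 8, it suffices to use $\tilde O(N/z^{29})$ listings in $G'$ and $\tilde O(n/z)$ further probes.

*Blocks.* Make each node of $W$ a *splitter* with probability $N/n$. Sort the nodes with each label, and cut the sequence before each splitter. The pieces are the *blocks*. W.h.p. there are $\tilde O(N)$ blocks, each with $\tilde O(n/N)$ nodes.

Independently, make each node of $W$ a *delegate* with probability $p=z^{220}N/n\le1$. In preprocessing we find all splitters and delegates and their labels, by tossing the coins for all of $V$ and probing only the selected nodes. This takes $\tilde O(z^{221}N)=\tilde O(n/z)$ probes. Afterwards, the block of a node is known as soon as its label is.

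W.h.p. each block has $\tilde O(z^{220})$ delegates. A *port* of a block $A$ is a pair $(v,j)$, where $v$ is a delegate of $A$ and $1\le j\le z^{20}$. It leads along the $j$-th edge of $v$ in $G'$, if there is one, to the block of the other endpoint. A block has $\tilde O(z^{240})$ ports, and reading a port takes one listing.

Let $\Gamma(A)$ be the set of blocks to which the ports of $A$ lead. It can be computed with $\tilde O(z^{220})$ listings. Call $A$ *wide* if $|\Gamma(A)|\ge z^{200}$, and *narrow* otherwise.

*Step 1: edges missed by narrow blocks.* Keep every edge of $G'$ that joins a narrow block $A$ to a block outside $\Gamma(A)$.

To count these edges, fix $G'$ and the blocks, and reveal the delegates of $A$ node by node. Call a node *novel* if it has an edge of $G'$ to a block not reached by the earlier delegates of $A$. Whether a node is novel is determined before its own coin is tossed. If there are $8\lambda z^{200}/p$ novel nodes, then w.h.p. at least $z^{200}$ of them are delegates, and $A$ is wide. Every node of $A$ with an edge to a block outside $\Gamma(A)$ is novel. So a narrow block contributes at most $8\lambda z^{220}/p=8\lambda n/N$ edges, and the total is $\tilde O(n)$.

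*Step 2: wide blocks.* In preprocessing, draw $T=N/z^{180}$ *hubs* uniformly among the blocks that have a delegate. Each hub reads each of its ports independently with probability $16\lambda z^{-89}$, and *marks* the blocks found. This takes $\tilde O(Tz^{240-89})=\tilde O(N/z^{29})$ listings. For each marked block, keep the first edge through which it was marked.

The *test* of a block reads each of its ports independently with probability $2\lambda z^{-111}$, using coins fixed by the random string. It takes $\tilde O(z^{129})$ listings. The block is *attached* if its test finds a marked block, and we then keep the edge of the first such port. We also keep all edges of $G'$ incident to blocks that are wide and not attached.

We bound the number of these last edges. Let $U$ be the union of $\Gamma(A)$ over the hubs $A$ drawn so far. Apply Lemma 11 with $\varphi_j(A)=|\Gamma(A)\setminus U|$ and with $B$ the number of blocks. At the end, w.h.p.,
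$$\sum_A|\Gamma(A)\setminus U|=\tilde O(N^2/T)=\tilde O(z^{180}N).$$
Hence only $\tilde O(N/z^{20})$ blocks have $|\Gamma(A)\setminus U|\ge z^{200}/2$. Together they are incident to $\tilde O(n)$ edges of $G'$.

Every other wide block $A$ has $|\Gamma(A)\cap U|\ge z^{200}/2$. Given the hubs, distinct blocks of $U$ are marked through distinct ports, and hence independently. So w.h.p. at least $z^{111}/2$ blocks of $\Gamma(A)$ are marked. The test of $A$ then fails with probability at most $e^{-\lambda}$. Thus w.h.p. all these blocks are attached, and Step 2 keeps $\tilde O(n)$ edges.

*Step 3: edges incident to attached blocks.* Give each node its list of edges in $G'$. The slot of a neighbor $u$ is nonempty if the block of $u$ is attached. Its tag is the label of the hub that first marked the block reached by the kept test edge. The tag is within $4+1+4+1+2=12$ kept edges of $u$.

Here $L=z^{20}$ and $M=N/z^{180}$, and reading a slot takes $\tilde O(z^{129})$ listings. Lemma 6 with $\beta=1$ gives stretch $52t$ and size $\tilde O(n)$. It uses $\tilde O((N/z^{179}+1)z^{149})=\tilde O(N/z^{30})$ listings.

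*Step 4: the remaining edges.* An edge inside a block is served with stretch $4$. Every other edge of $G'$ not yet treated joins distinct narrow blocks $A,A'$ with $A'\in\Gamma(A)$ and $A\in\Gamma(A')$. Let $K$ be the graph of all such pairs, on the known set of blocks that have a delegate. Represent each edge of $K$ by the first edge of $G'$ that joins the two blocks and is incident to a delegate.

The graph $K$ has maximum degree below $z^{200}$. Listing $A$ in $K$ requires computing $\Gamma(A)$ and, if $A$ is narrow, $\Gamma(A')$ for each $A'\in\Gamma(A)$. This takes $\tilde O(z^{420})$ listings in $G'$.

Let $\tau$ be the least integer with $z^\tau\ge\max(N,|V(K)|)$. Then $650\le\tau\le t$ and $z^\tau=\tilde O(zN)$. Apply Lemma 7 to $K$ with $b=z$, $\Delta=z^{200}$ and $h=650$, and keep the representatives of the edges of its spanner. There are $\tilde O(zN)=\tilde O(n)$ of them. A path of at most $2t-1$ edges of $K$ visits at most $2t$ blocks, so the stretch is at most $(2t-1)+4\cdot2t<10t$. The number of listings in $G'$ is
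$$\tilde O\big(z^{420}(z^{201-650}N+z^{130000})\big)=\tilde O(N/z^{29}),$$
since $N\ge z^{200000}$.

Membership in the sets kept in Steps 1 and 2 is decided by the preprocessing and by reading all ports of the two blocks of the queried edge. This is also within the budget. ∎

### A.7 Proof of Lemma 10

Draw $\lambda n^{1/5}$ uniform nodes as centers. Label each node of degree at least $n^{4/5}$ with the first center adjacent to it, and keep that edge. If there is no such center, the node is its own label; w.h.p. this never happens. A label is found with $\tilde O(n^{1/5})$ adjacency probes.

Split $V$ into intervals of $n^{7/10}$ consecutive nodes. Within each interval, split the nodes with each label into consecutive *groups* of $\sqrt{n/s}$ nodes, the last possibly smaller. The number of groups is at most
$$\sqrt{ns}+\tilde O(n^{3/10}\cdot n^{1/5})=\tilde O(\sqrt{ns}).$$
Keep the first edge between each pair of adjacent groups. This gives size $\tilde O(ns)$. Two nodes of a group are joined by at most two kept edges, so the stretch is at most $5$.

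To answer a query, compute all labels in the intervals of its two endpoints, with $\tilde O(n^{9/10})$ probes. This identifies the two groups. Then test the $O(n/s)$ pairs of nodes between them. ∎
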